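\documentclass[a4paper,10pt]{article}

\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\B}{{\mathbb B}}
\newcommand{\rd}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\wt}{\widetilde}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rmk}{Remark}[section]

\begin{document}

\title{On blow-up and non-uniqueness for energy critical Schr\"odinger maps into negatively curved targets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a compact K\"ahler threefold of strictly negative sectional curvature, and a smooth finite energy Schr\"odinger map from $\R^2$ into it which blows up in finite time. The target contains no harmonic sphere. Hence the threshold principle, which holds for the harmonic map heat flow and for wave maps, is false for Schr\"odinger maps into general K\"ahler manifolds. Reversing the time, we obtain a nonconstant weak solution in $L^\infty_t\dot H^1_x$ with constant initial data. The proof produces an exponentially localized solitary wave and makes it collapse at the pseudo-conformal rate.
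\end{abstract}

\section{Introduction}

Let $(M,g,J)$ be a compact K\"ahler manifold, embedded isometrically in a Euclidean space. This paper concerns the Cauchy problem for Schr\"odinger maps from the plane into $M$:
\begin{equation}\label{SM}
\rd_t u=J\sum_{k=1}^2D_k\rd_ku,\qquad u|_{t=t_0}=u_0,
\end{equation}
where $D$ is the covariant derivative along $u=u(x,t)$. When $M$ is the sphere ${\mathbb S}^2$, this is the Landau--Lifshitz equation $\rd_tu=u\times\Delta u$. The energy
\[
{\mathcal E}(u)=\frac12\int_{\R^2}|\nabla u|^2\,dx
\]
is conserved, and it is invariant under the scaling of the equation.

The central question for large data is whether a singularity can form only through the concentration of a harmonic sphere. In particular, one asks whether all smooth solutions are global when $M$ has negative curvature. Our main theorem answers both questions in the negative.

\begin{thm}\label{T1}
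(Blow-up) There exist a compact K\"ahler manifold $M$ of complex dimension $3$ with strictly negative sectional curvature, a point $Q\in M$, and a smooth radial solution $u:\R^2\times[-T,0)\to M$ to (\ref{SM}) such that $u(t)-Q$ is a Schwartz function for each $t$, and
\begin{equation}\label{rate}
|u(x,t)-Q|+|t|\,|\nabla u(x,t)|\le Ce^{-|x|/(2|t|)},\qquad
\lim_{t\uparrow0}\,|t|\,\|\nabla u(t)\|_{L^\infty}>0 .
\end{equation}
In particular, the whole energy concentrates at the origin as $t\uparrow0$. The same target admits a nonconstant, smooth, exponentially localized solution which is periodic in time.
\end{thm}

Let ${\bf J}(q)$ be the orthogonal projection onto $T_qM$ followed by $J$. A map $u\in L^\infty_t\dot H^1_x$ into $M$ is called a weak solution if, in the sense of distributions,
\begin{equation}\label{weak}
\rd_tu=\sum_{k=1}^2\big\{\rd_k({\bf J}(u)\rd_ku)-(\rd_k{\bf J}(u))\rd_ku\big\}.
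\end{equation}

\begin{thm}\label{T2}
(Non-uniqueness) There is a compact K\"ahler threefold of strictly negative sectional curvature for which (\ref{SM}), with a constant datum $u|_{t=0}\equiv Q$, has a nonconstant weak solution in $C([0,T]:Q+L^2)\cap L^\infty([0,T]:\dot H^1)$. This solution is smooth except at the point $(x,t)=(0,0)$.
\end{thm}

\begin{rmk}
(a) A negatively curved manifold contains no nonconstant harmonic sphere. For every such compact target, the two dimensional harmonic map heat flow \cite{ES,St} and wave map equation \cite{ST} are globally regular. The threshold conjecture predicts that Schr\"odinger maps, too, are global and scatter below the least energy of a harmonic sphere. It is usually formulated for ${\mathbb S}^2$ and for the hyperbolic plane ${\mathbb H}^2$, where the threshold is infinite; see \cite{Tat,DM}. Theorem \ref{T1} shows that both assertions fail for general K\"ahler targets, and already for negatively curved ones.\par
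(b) Global regularity is known for small data \cite{BIKT1,Li,DM}, and for equivariant maps below the threshold into ${\mathbb S}^2$ and ${\mathbb H}^2$ \cite{BIKT2,BIKT3}. The blow-up solutions of \cite{MRR,Pe} concentrate a harmonic sphere. Recently Wei \cite{Wei} and Chung and Han \cite{CH} found solitary waves into ${\mathbb S}^2$ below the threshold. These do not scatter, but they are global and smooth. To our knowledge, Theorem \ref{T1} gives the first planar singularity without a harmonic sphere. For wave maps into negatively curved targets, blow-up is known in supercritical dimensions; see \cite{DG}.\par
(c) McGahagan \cite{Mc} proved the uniqueness of regular solutions. For ${\mathbb S}^2$, Shimizu \cite{Sh} extended it to $C_tL^\infty_x\cap L^\infty_t(\dot H^1_x\cap\dot H^2_x)$. Theorem \ref{T2} says that negative curvature does not give uniqueness in $L^\infty_t\dot H^1_x$, even when one of the two solutions is constant. The other solution does not satisfy the energy inequality at $t=0$.\par
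(d) Our metric is $C^\infty$ and is constructed for the purpose. We do not decide global regularity for ${\mathbb S}^2$ or ${\mathbb H}^2$. The theorem shows that a proof for ${\mathbb H}^2$ has to use more than the sign of the curvature.
\end{rmk}

The proof has three steps. First, we find a negatively curved metric with a circle action which carries a rotating solitary wave. Its profile follows a long geodesic, along which the moment map of the action changes sign. This is the main step. Second, we solve the equation in similarity variables, regarding the radius as the evolution variable. This gives one exact collapsing solution near the origin and another one near infinity. We let both drift logarithmically slowly along a second symmetry, so that the time can be read off from the position in the target. Third, we glue the two solutions and absorb the error into the metric. Thanks to the slow drift, the correction vanishes to infinite order along the solitary wave, and the curvature stays negative.

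Several tools are borrowed. The model metric is given by Calabi's ansatz \cite{Ca} in the momentum form of \cite{HS}. Gluing such a model into a ball quotient along a divisor goes back to Mostow and Siu \cite{MS}; see also \cite{Zh,GH}. They take branched covers, whereas we take a quotient. Solving sideways in Gevrey classes is classical, and is used in control theory \cite{MRRo,LR}. The idea of satisfying the conservation laws first and designing the nonlinearity afterwards is taken from Tao's work \cite{Tao} on supercritical Schr\"odinger systems.\bigskip

In Section 2 we introduce the model, state three propositions, prove the last of them, and deduce the theorems. The first two propositions are proved in Sections 3 and 4. Section 5 contains the proofs of two geometric lemmas.

We close this section with notation. The K\"ahler form of $g$ is $\omega(X,Y)=g(iX,Y)$. For a real function $\phi$ on a domain of $\C^n$, with Euclidean Hessian $\phi''$, we set
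\[
g[\phi](X,X)=\sum\phi_{a\bar b}X^a\overline{X^b}=\tfrac14\big(\phi''(X,X)+\phi''(iX,iX)\big).
\]
The K\"ahler form of $g[\phi]$ is the exterior derivative of the $1$-form $X\mapsto-\frac14d\phi(iX)$. A function is called \emph{Gevrey} if its derivatives of order $m$ are locally bounded by $C^{m+1}(m!)^{3/2}$. This class contains cut-off functions, and it is stable under products, composition, differentiation, integration and inversion. We fix an even Gevrey function $\chi$ with support in $(-1,1)$ and $\chi=1$ on $[-\frac12,\frac12]$. The modified Bessel functions are $I_0$ and $K_0$. For a function of $y\ge0$ and large $s$, we write $f=\cO(s^{-n})$ if
\[
|(s\rd_s)^j\rd_y^lf|\le C_{j,l}\,s^{-n}e^{-y/2}\qquad\text{for all }j,l\ge0 .
\]
For a function of $s$ with values in a Banach space, the same symbol means $\|(s\rd_s)^jf\|\le C_js^{-n}$ for all $j$.

\section{Main argument}

\subsection{The model metric}

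Let $p$ be a large prime, and put
\[
\Omega=\{(z,w)\in\C^2\times\C:\ |z|<1,\ |w|^2<(1-|z|^2)^p\},
\]
\[
h=-p\log(1-|z|^2),\qquad \varrho=h+\log|w|^2\in[-\infty,0).
\]
The relation $w=z_3^p$ identifies $\Omega$ with the quotient of the unit ball $\B^3\ni(z,z_3)$ by the rotation $z_3\mapsto e^{2\pi i/p}z_3$.

Choose a Gevrey function $b$ on $[1,\infty)$ with
\[
b'>0,\qquad b(1)=\frac{\sqrt p}2,\qquad b(\tau)=\frac{\tau^{3/2}}2\ \ (\tau\ge p),\qquad
\int_1^p\frac{b(\tau)}{\tau^2}\,d\tau=\sqrt p\,\Big(1-\frac1p\Big).
\]
This is possible because the last condition prescribes the value $\sqrt p\in(b(1),b(p))$ for a weighted mean of $b$. We set
\[
\psi(\tau)=\frac1{\sqrt p}+\int_1^\tau\frac{b(\tau')}{\tau'^2}\,d\tau',\qquad
\Theta(\tau)=\tau\Big(\psi(\tau)^2-\frac1p\Big).
\]
Then $\Theta(1)=0$, $\Theta'(1)=1$, $\Theta>0$ on $(1,\infty)$, and $\Theta=\tau^2-\tau/p$ for $\tau\ge p$. We define $\tau:\Omega\to[1,\infty)$ and $\eta:\Omega\to\C$ by
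\[
\varrho=-\int_\tau^\infty\frac{d\tau'}{\Theta(\tau')},\qquad
\eta=\frac w{|w|}\int_1^\tau\frac{d\tau'}{2\sqrt{\Theta(\tau')}} .
\]
Both $(\tau-1)e^{-\varrho}$ and $|\eta|^2e^{-\varrho}$ are positive Gevrey functions of $e^\varrho=|w|^2e^h\in[0,1)$. Hence $\tau$ and $\eta$ are Gevrey on $\Omega$, and
\[
g_0=g\Big[h+\int_{-\infty}^\varrho(\tau-1)\,d\varrho\Big]
\]
is a Gevrey K\"ahler metric on $\Omega$. For $w\ne0$ it reads
\begin{equation}\label{g0}
g_0(X,X)=\tau\,g[h](X,X)+\Theta(\tau)\,|\rd\varrho(X)|^2 .
\end{equation}
On $\{\tau\ge p\}$ we have $p\tau=(1-e^{\varrho/p})^{-1}$, so that $g_0$ is the complex hyperbolic metric $g[-\log(1-|z|^2-|z_3|^2)]$ there. The automorphisms of $\B^3$ which preserve $\{z_3=0\}$ preserve $e^{\varrho/p}=|z_3|^2/(1-|z|^2)$. They act isometrically on $(\Omega,g_0)$, and transitively on each level set of $\tau$.

We write $\|\phi\|=\sum_{j\le4}\sup_\Omega|\nabla^j\phi|$, computed with $g_0$. The next two lemmas are proved in Section 5.

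\begin{lem}\label{L1}
(Curvature) There is $\ep_0=\ep_0(p)>0$ such that $g_0+g[\phi]$ is a K\"ahler metric of strictly negative sectional curvature whenever $\|\phi\|<\ep_0$.
\end{lem}

\begin{lem}\label{L2}
(Compact target) Every compact subset of $(\Omega,g_0)$ has a neighborhood which embeds holomorphically and isometrically into a compact K\"ahler threefold of strictly negative sectional curvature.
\end{lem}

\subsection{A solitary wave and its collapse}

For an even integer $L>0$, let $W={\rm diag}(1,1,-L)$. Let $R_\sigma$ be the real rotation by the angle $\sigma$ in the variables $(z_1,z_2)$. We denote by $G$ the group generated by all $e^{i\vt W}$ and $R_\sigma$, the complex conjugation, and the reflection $z_2\mapsto-z_2$. The real surface
\[
S=\{(z_1,0,w)\in\Omega:\ z_1,w\in\R\}
\]
is the fixed set of the last two maps. Thus it is totally geodesic for every $G$-invariant metric.

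Consider a K\"ahler metric on $\Omega$ which is invariant under all $e^{i\vt W}$, and let $\Gamma$ denote its Christoffel symbols. Equation (\ref{SM}) reads $\rd_tu=i(\Delta u+\sum_k\Gamma(u)(\rd_ku,\rd_ku))$. Hence $e^{itW}U(|x|)$ is a solution if
\begin{equation}\label{sol}
U''+y^{-1}U'+\Gamma(U)(U',U')=WU .
\end{equation}
Likewise,
\begin{equation}\label{ans}
u(x,t)=e^{isW}V(y,s),\qquad s=-1/t,\quad y=s|x|,
\end{equation}
is a solution for $t<0$ if
\begin{equation}\label{V}
V_{yy}+y^{-1}V_y+\Gamma(V)(V_y,V_y)+i\big(iWV+V_s+s^{-1}yV_y\big)=0 .
\end{equation}

\begin{prop}\label{P1}
If $p$ is large, there exist an even $L$, a $G$-invariant Gevrey function $\phi$ with compact support in $\Omega\setminus\{0\}$ and $\|\phi\|<\ep_0/2$, and a solution $U:[0,\infty)\to S$ to (\ref{sol}) for the metric $g_1=g_0+g[\phi]$, with the following properties.\\
(i) $U(|x|)$ is smooth on $\R^2$. For large $y$, its third component vanishes, $U=(a_0K_0(y),0,0)+O(e^{-2y})$ with $a_0>0$, and $U'=O(e^{-y})$.\\
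(ii) There is $y_*\in(0,\infty)$ such that $\tau\circ U$ takes the value $\tau(U(y_*))$ only once on $[0,\infty]$, and $(\tau\circ U)'(y_*)\ne0$. At $y_*$, the first component $U_1$ is nonzero, and $U'$ and $WU$ are linearly independent.
\end{prop}

From now on we put $\sigma(s)=1/\log s$.

\begin{prop}\label{P2}
Let $0<y_-<y_*<y_+$. For large $s$, equation (\ref{V}) for the metric $g_1$ has smooth solutions $V^{\rm in}$ on $\{0\le y\le y_+\}$ and $V^{\rm out}$ on $\{y\ge y_-\}$, each of which is equal to $R_{\sigma(s)}U+\cO(s^{-1})$. Moreover, $V^{\rm in}(|x|,s)$ is smooth at $x=0$.
\end{prop}

\begin{prop}\label{P3}
There are a function $\wt\phi\in C_c^\infty(\Omega)$, invariant under all $e^{i\vt W}$ and with $\|\wt\phi\|<\ep_0/2$, and a map $V=R_{\sigma(s)}U+\cO(s^{-1})$ with $V(|x|,s)$ smooth, such that the following holds for the metric $g_1+g[\wt\phi]$. The map $V$ solves (\ref{V}) for all $y>0$ and all large $s$, and $U$ still solves (\ref{sol}).
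\end{prop}

We postpone the proofs of the first two propositions, and derive the third one from them.\bigskip

\noindent{\it Proof of Proposition \ref{P3}.}
\emph{Step 1: a totally real submanifold.}
Let $I\ni y_*$ be a small open interval, and let $I'\subset I$ be a compact interval of positive length. We glue $V^{\rm in}$ to $V^{\rm out}$ by a cut-off in $y$ which varies only in $I'$. The result $V$ equals $R_{\sigma(s)}U+\cO(s^{-1})$. Let $f$ be the left side of (\ref{V}) for $V$ and $g_1$. Then $f=\cO(s^{-1})$, and $f=0$ for $y\notin I'$.

We have $s=e^{1/\sigma}$ and $\rd_\sigma=-\sigma^{-2}s\rd_s$. Therefore a function which is $\cO(s^{-1})$, extended by zero to $\sigma\le0$, is smooth in $(y,\sigma)$. We call a smooth function \emph{flat} if it vanishes for $\sigma\le0$. In particular,
\[
\Xi(y,\vt,\sigma)=
\begin{cases}
e^{i\vt W}V(y,e^{1/\sigma})&(\sigma>0),\\
e^{i\vt W}R_\sigma U(y)&(\sigma\le0)
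\end{cases}
\]
is smooth. Its partial derivatives at $(y_*,0,0)$ are $U'$, $iWU$ and $(0,U_1,0)$. They are linearly independent over $\C$ by Proposition \ref{P1} (ii), and the circle $\Xi(y_*,\cdot,0)$ is embedded. If $I$ and $\sigma_0$ are small, $\Xi$ therefore embeds $I\times(\R/2\pi{\mathbb Z})\times(-\sigma_0,\sigma_0)$ as a totally real submanifold $\Sigma$. We may also assume that $\tau\circ U$ is injective on $I$, and that it takes no value of $\tau(U(I))$ on $[0,\infty]\setminus I$.

\emph{Step 2: the conservation laws.}
We pull back $g_1$ and its K\"ahler form by $(y,\vt,s)\mapsto e^{i\vt W}V(y,s)$ for all $y\ge0$, and denote the components by $g_{ab}$ and $\omega_{ab}$. They do not depend on $\vt$. Since $\omega$ is closed and decays as $y\to\infty$,
\[
\omega=d\mu\wedge d\vt+d\nu\wedge ds,\qquad
\mu=-\int_y^\infty\omega_{y\vt}\,dy',\quad \nu=-\int_y^\infty\omega_{ys}\,dy' .
\]
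The inner product of $f$ with a coordinate vector $\rd_a$ is
\[
f_a=y^{-1}(yg_{ya})_y-\tfrac12\rd_ag_{yy}+\omega(\rd_\vt+\rd_s+s^{-1}y\rd_y,\ \rd_a).
\]
Explicitly,
\begin{equation}\label{laws}
\begin{aligned}
f_y&=\tfrac12y^{-2}(y^2g_{yy})_y-(\mu+\nu)_y,\\
f_\vt&=y^{-1}(yg_{y\vt})_y+\mu_s+s^{-1}y\mu_y,\\
f_s&=y^{-1}(yg_{ys})_y-\tfrac12\rd_sg_{yy}-\mu_s+s^{-1}y\nu_y .
\end{aligned}
\end{equation}
By the conjugation symmetry, $U'\perp iWU$. By the reflection symmetry, $(0,U_1,0)$ is orthogonal to $U'$ and $iU'$. Since $V_s=\sigma'\rd_\sigma R_\sigma U+\cO(s^{-2})$, we obtain
\[
g_{yy}-|U'|_{g_1}^2,\ \ \mu-\mu^0,\ \ g_{y\vt}=\cO(s^{-1}),\qquad g_{ys},\ \ \nu=\cO(s^{-2}),
\]
where $\mu^0=-\int_y^\infty g_1(U',WU)\,dy'$. From (\ref{sol}) we have $(y^2|U'|_{g_1}^2)'=2y^2(\mu^0)'$, and integration gives $\int_0^\infty\mu^0y\,dy=0$.

By adding multiples of fixed bump functions supported in $I'$, we can thus choose $\wt\mu=\mu+\cO(s^{-1})$ and $\wt\nu=\nu+\cO(s^{-2})$ such that
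\begin{equation}\label{mom}
\int_0^\infty\wt\mu\,y\,dy=\int_0^\infty\wt\nu\,y\,dy=0,\qquad
\int_0^\infty(\wt\mu+\wt\nu-\mu^0)\,y\log y\,dy=0 .
\end{equation}
We then define
\[
y^2\wt g_{yy}=2\int_0^yy^2(\wt\mu+\wt\nu)_y\,dy,\qquad
y\wt g_{y\vt}=-\int_0^yy\,(\wt\mu_s+s^{-1}y\wt\mu_y)\,dy,
\]
\[
y\wt g_{ys}=\int_0^yy\,\big(\tfrac12\rd_s\wt g_{yy}+\wt\mu_s-s^{-1}y\wt\nu_y\big)\,dy .
\]
With tildes, the three expressions (\ref{laws}) vanish identically. By (\ref{mom}), the first two integrals vanish when taken over $(0,\infty)$. So does the third one, because
\[
\frac12\int_0^\infty\wt g_{yy}\,y\,dy=-\int_0^\infty y^2\log y\,(\wt\mu+\wt\nu)_y\,dy=2\int_0^\infty\mu^0\,y\log y\,dy
\]
does not depend on $s$. Recall that $f=0$ outside $I'$. Integrating (\ref{laws}) from $0$ and from $\infty$, we see that $\wt g_{ya}=g_{ya}$ on both sides of $I'$. On $I'$, the differences $\wt g_{yy}-g_{yy}$ and $\wt g_{y\vt}-g_{y\vt}$ are $\cO(s^{-1})$, and $\wt g_{ys}-g_{ys}=\cO(s^{-2})$.

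We leave the other components of the metric unchanged. Since $ds=-s\sigma^{-2}d\sigma$, the tensor $\wt g-g$ and the $1$-form $(\wt\mu-\mu)d\vt+(\wt\nu-\nu)ds$ are flat on $\Sigma$. They are independent of $\vt$ and supported in $\{y\in I'\}$.

\emph{Step 3: the potential.}
Write $q=(y,\vt,\sigma)$. Near $\Sigma$ we use the coordinates $(q,n)\mapsto\Xi(q)+i\sum_an_a\rd_a\Xi(q)$, $n\in\R^3$. On $\Sigma$ we have $i\rd_a=\rd_{n_a}$, and the circle acts by translation in $\vt$. We look for the potential in the form
\[
\wt\phi=\sum_aA_an_a+\sum_{a,b}B_{ab}n_an_b+n_y^2\sum_aC_an_a ,
\]
with coefficients depending on $(y,\sigma)$.

The K\"ahler form of $g[\wt\phi]$ restricts to $-\frac14d(\sum A_adq_a)$ on $\Sigma$. We take $\sum A_adq_a$ to be $-4$ times the $1$-form of Step 2. The quadratic term adds $\frac12B_{ab}$ to the metric induced on $\Sigma$, and we choose it so that this metric becomes $\wt g$. Formula (\ref{laws}) is valid for the new metric as well. Thus the new residual $f$ is orthogonal to $\Sigma$.

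The cubic term $\phi_c$ does not change the metric at the points of $\Sigma$. For $X$ tangent to $\Sigma$ and any $Y$, it changes the inner product of $\Gamma(X,X)$ and $Y$ by
\[
(\rd_Xg[\phi_c])(X,Y)-\tfrac12(\rd_Yg[\phi_c])(X,X)=-\tfrac18\phi_c'''(Y,iX,iX).
\]
Take $X=\rd_y$. This quantity is zero if $Y$ is tangent to $\Sigma$, and it is $-\frac14C_a$ or $-\frac34C_a$ if $Y=\rd_{n_a}$. Hence a unique choice of the $C_a$ makes $f$ vanish.

All the coefficients are flat and supported in $\{y\in I'\}$. We multiply $\wt\phi$ by $\chi(|n|/n_0)\chi(\sigma/\sigma_1)$ with $n_0$ small and fixed. By flatness, $\|\wt\phi\|\to0$ as $\sigma_1\to0$. If $n_0$ and $\sigma_1$ are small, $\tau({\rm supp}\,\wt\phi)$ is a compact subset of $\tau(U(I))$. So the support is avoided by $V(y,s)$ and $U(y)$ when $y\notin I$ and $s$ is large. Consequently $V$ solves (\ref{V}) for all $y$ when $s$ is large. Finally, $\wt\phi$ vanishes to infinite order along $U$, so (\ref{sol}) is unaffected. \hfill$\square$\bigskip

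\noindent{\it Proof of Theorems \ref{T1} and \ref{T2}.}
By Lemma \ref{L1}, the metric $g_0+g[\phi+\wt\phi]$ has negative sectional curvature. For this metric, (\ref{ans}) is a solution on some $[-T,0)$, and $e^{itW}U(|x|)$ is a periodic solution. Their images and the support of $\phi+\wt\phi$ lie in a compact subset of $\Omega$. We apply Lemma \ref{L2} to this set, and add $g[\phi+\wt\phi]$ to the metric of the compact manifold so obtained. This defines $M$, and $Q$ is the image of $0$. The decay and (\ref{rate}) follow from $V=R_{\sigma(s)}U+\cO(s^{-1})$. This proves Theorem \ref{T1}.

The map $u(x,-t)$ solves (\ref{SM}) on $(0,T]$ for the target $(M,g,-J)$. It has constant positive energy, and it tends to $Q$ in $L^2$ as $t\to0$. Away from $x=0$, the difference $u-Q$ and all its derivatives tend to zero. Hence it is a weak solution in the sense of (\ref{weak}) with datum $Q$, and Theorem \ref{T2} follows. \hfill$\square$

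\section{Proof of Proposition \ref{P1}}

We solve (\ref{sol}) in $S$, starting from $y=\infty$. The solution first runs along the axis $\{w=0\}$, and becomes almost a geodesic in the variable $-\log y$. A first perturbation of the metric pushes it off the axis. It then travels into the region where $\tau$ is large, and there the force $WU$ slows it down. It has to come to rest exactly, which is two conditions. We meet them by adjusting the amplitude at infinity and the size of a second perturbation.

We put $k=2/\sqrt p$. The parameters below are chosen in the order $p$, $\Lambda$, $\Phi_0$, $\eta_1$, $\ell_0$, $L$, and we write $\delta=\Lambda/L$.

\subsection{Coordinates and the outer part}

Define $\hat\xi$ and $\xi$ by
\[
|z|=\tanh(k\hat\xi/2),\qquad \xi=\hat\xi-k^{-1}\log(2/\delta).
\]
Then $(\xi,\eta)$ are coordinates on $S\cap\{z_1>0\}$. By (\ref{g0}),
\[
g_0|_S=d\eta^2+\tau\,d\xi^2,\qquad \tau=\tau(\eta)=1+\eta^2+O(\eta^4),\qquad \tau_\eta=2\sqrt\Theta\ \ (\eta\ge0).
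\]
A direct computation shows that the vector field $WU=z_1\rd_{z_1}-Lw\rd_w$ on $S$ is
\begin{equation}\label{force}
WU=-\frac L2\big(m_\delta'(\xi)\,\rd_\xi+m_\delta(\xi)\,\tau_\eta\,\rd_\eta\big),\qquad
m_\delta=1-\frac pL\sinh^2\frac{k\hat\xi}2 .
\end{equation}
For fixed $\Lambda$, the function $m_\delta(\xi)$ is a polynomial in $\delta$, and $m_0(\xi)=1-\frac p{2\Lambda}e^{k\xi}$.

On the axis $\eta=0$, equation (\ref{sol}) for $g_0$ becomes
\[
\hat\xi''+y^{-1}\hat\xi'=\hat\xi+N(\hat\xi),\qquad N(\hat\xi)=k^{-1}\sinh(k\hat\xi)-\hat\xi .
\]
For $a\in[\frac32,\frac52]$ we solve it in the form
\[
\hat\xi(y)=aK_0(y)+\int_y^\infty\big(K_0(y)I_0(y')-I_0(y)K_0(y')\big)N(\hat\xi(y'))\,y'dy' .
\]
The kernel lies between $0$ and $K_0(y)I_0(y')$. On the set $\{0\le\hat\xi\le4K_0\}$ with the norm $\sup|\hat\xi|/K_0$, the right side has Lipschitz constant at most
\[
\int_0^\infty I_0K_0\,\big(\cosh(4kK_0)-1\big)\,y\,dy,
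\]
which tends to $0$ with $k$. We fix $p$ so that this constant is at most $1/16$ and $k<1/6$.

We obtain a solution $\hat\xi_a$, continuous in $a$, with $K_0\le\hat\xi_a\le4K_0$. At infinity, $\hat\xi_a-aK_0$ and its derivative are $O(e^{-2y})$. Since $(y\hat\xi_a')'>0$, we have $\hat\xi_a'<0$. As $y\to0$, uniformly in $a$,
\begin{equation}\label{speed}
-y\hat\xi_a'(y)\to c=c(a):=a+\int_0^\infty I_0N(\hat\xi_a)\,y\,dy\ \in\ \big[a,\,a+\tfrac14\big].
\end{equation}

\subsection{The first perturbation}

Let $A\ge0$ be a nonzero Gevrey function with support in $(-1,0)$. We put
\[
\upsilon_1=\delta^{-1/2}\im(\bar z_1z_2),\qquad \upsilon_2=(2\delta)^{-1}\arg(z_1^2+z_2^2),
\]
\[
\phi_1=-\Lambda^{-5}A(\xi)\,\chi(\upsilon_1)\,\chi(|\eta|)\,\re\big(\eta\,e^{i\Lambda\upsilon_2}\big).
\]
For small $\delta$ we have $|z_1^2+z_2^2|^2=|z|^4-4\delta\upsilon_1^2>0$ on the support. The factor $e^{i\Lambda\upsilon_2}$ is the phase of $(z_1^2+z_2^2)^{L/2}$. Hence $\phi_1$ is well defined, Gevrey and $G$-invariant, with compact support in $\Omega\setminus\{0\}$.

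To estimate it, we use the holomorphic coordinates $\zeta$ given by
\[
z_1=1-\delta\zeta_1,\qquad z_2=\delta^{1/2}\zeta_2,\qquad w=\delta^{p/2}\zeta_3 .
\]
We have $(1-|z|^2)/\delta=2\re\zeta_1-|\zeta_2|^2-\delta|\zeta_1|^2$. It follows that $g_0,\xi,\eta,\upsilon_1,\upsilon_2$ are smooth in $(\zeta,\delta)$ up to $\delta=0$, on the domain $2\re\zeta_1-|\zeta_2|^2>|\zeta_3|^{2/p}$. Every point can be moved by $G$ to a point with $z_2\in i\R$ and $z_1\ge|z_2|$. For the points of ${\rm supp}\,\phi_1$, the resulting $\zeta$ lies in a fixed compact subset of this domain. Therefore
\[
\|\phi_1\|\le C(p)\Lambda^{-1}\qquad\text{for all small }\delta .
\]

Now let $\delta=0$. Then $\upsilon_2=\im(\zeta_2^2/2-\zeta_1)$, and $\zeta_1=e^{-k\xi}$ on $S$. The main part of $g[\phi_1]$ arises when both derivatives fall on $e^{i\Lambda\upsilon_2}$. Since $\upsilon_2=0$ on $S$, we get
\[
g[\phi_1]\big|_S=\frac{k^2}{4\Lambda^3}\,e^{-2k\xi}A(\xi)\,\chi(\eta)\,\eta\,d\xi^2+O(\Lambda^{-4})
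\]
in every $C^j$ norm. Let $\gamma(\ell)=(\xi(\ell),\eta(\ell))$ be the unit speed geodesic of $(g_0+g[\phi_1])|_S$ which equals $(\ell,0)$ for $\ell\le-1$. On $[-1,0]$ it stays within $O(\Lambda^{-3})$ of $(\ell,0)$ in $C^1$, and
\[
\ddot\eta=\eta+\frac{k^2}{8\Lambda^3}e^{-2k\ell}A(\ell)+O(\Lambda^{-4}).
\]
Thus $\eta_0=\eta(0)$ and $\dot\eta(0)$ are positive and comparable to $\Lambda^{-3}$.

For $\ell\ge0$ the geodesic runs in the unperturbed metric. The momentum $P_*=\tau\dot\xi$ is constant, and $P_*\to1$ as $\Lambda\to\infty$. We have $\ddot\eta=\frac12\tau_\eta\dot\xi^2>0$, so $\eta$ increases to infinity. From $\dot\eta^2=1-P_*^2/\tau$ we get $P_*^2\le\tau(\eta_0)$ and
\[
0<\frac{d\xi}{d\eta}=\frac{P_*}{\sqrt{\tau(\tau-P_*^2)}}\le\frac1{\sqrt{\tau(\eta)-\tau(\eta_0)}} .
\]
Here $\tau(\eta)-\tau(\eta_0)\ge\frac14(\eta^2-\eta_0^2)$ for small $\eta\ge\eta_0$, and $\tau$ grows exponentially. Hence $\xi$ increases to a limit
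\[
\xi_\infty\le2\log(1/\eta_0)+C(p)\le6\log\Lambda+C(p).
\]
Since $6k<1$, we have $\Lambda^{-1}e^{k\xi_\infty}\to0$ as $\Lambda\to\infty$. We fix $\Lambda$ so large that $\|\phi_1\|<\ep_0/10$ and
\begin{equation}\label{exit}
|P_*-1|<\frac14,\qquad m_0>\frac12\ \ \text{and}\ \ -\frac14<\frac{m_0'}{m_0}<0\quad\text{on }(-\infty,\xi_\infty+1].
\end{equation}

\subsection{The second perturbation}

Let $\chi_1$ be a Gevrey function which is $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. For a Gevrey function $\Phi_0$ with compact support in $(-\infty,0)$ and for large $\eta_1$, we put
\[
\Phi=\Phi_0(\delta^{-1}\log|z|),\qquad \phi_2=\phi_2^{\eta_1}=\chi_1(|\eta|-\eta_1)\,\Phi .
\]
The function $\Phi$ is a smooth function of $(\xi,\delta)$, equal to $\Phi_0(-e^{-k\xi})$ at $\delta=0$. We claim that, uniformly for small $\delta$,
\begin{equation}\label{small2}
\|\phi_2\|\le C(p)\sup|\Phi_0|+C(p,\Phi_0)\,\tau(\eta_1)^{-1/2}.
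\end{equation}
Indeed, $\hat\xi$ is the distance from the origin in $(\B^2,g[h])$, so the covariant derivatives of $\Phi$ on $\B^2$ are bounded uniformly in $\delta$. By an automorphism, it suffices to consider a point $(z,z_3)=(0,r)$, where $1-r^2=1/(p\tau)$. Around it we use the isometric chart
\[
(z',z_3')\mapsto\frac{(\sqrt{1-r^2}\,z',\ z_3'+r)}{1+rz_3'}
\]
of $\B^3$. At the center of this chart, the derivatives of $z$ are $O(\tau^{-1/2})$. Those of $\log\tau$, and hence of $|\eta|$, are $O(1)$. This gives (\ref{small2}).

We choose $\Phi_0$ affine near $-e^{-k\xi_\infty}$, in such a way that
\[
\Phi(\xi_\infty)=0,\qquad \Phi_\xi(\xi_\infty)=-4\qquad\text{at }\delta=0 .
\]
By shrinking its support, we make $\sup|\Phi_0|$ so small that $\|\phi_2^{\eta_1}\|<\ep_0/10$ for all large $\eta_1$. There is $r_0\in(0,1)$ such that, for small $\delta$, the restriction of $\Phi$ to $\{z_2=0\}$ is harmonic where $|\xi-\xi_\infty|<r_0$. In this strip of $S$, for $\eta>0$, the relation $d\eta=\frac12\sqrt\Theta\,d\varrho$ gives
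\begin{equation}\label{g2}
g[\phi_2]\big|_S=\frac\Phi4\Big(\chi_1''+\frac{\Theta'}{\sqrt\Theta}\chi_1'\Big)d\eta^2
+\frac12\chi_1'\Phi_\xi\,d\eta\,d\xi+\frac12\Phi\sqrt\Theta\,\chi_1'\,d\xi^2 .
\end{equation}
In particular, this vanishes in the region ${\mathcal R}=\{|\xi-\xi_\infty|<r_0,\ \eta>\eta_1+1\}$.

For $\beta\in[0,2]$, let $g^\beta=g_0+g[\phi_1+\beta\phi_2]$. At $\delta=0$, let $\gamma_\beta$ be the geodesic of $g^\beta|_S$ which agrees with $\gamma$ until $\eta=\eta_1$. We follow it through the layer $\eta_1\le\eta\le\eta_1+1$. Put $\ep=1/\tau(\eta_1)$ and $P=g^\beta(\dot\gamma_\beta,\rd_\xi)$. At the entrance we have $P=P_*$ and
\begin{equation}\label{boot}
|\xi-\xi_\infty|+|\dot\xi|=O(\ep).
\end{equation}
As long as (\ref{boot}) holds, we have $\Phi=O(\ep)$ and $\dot\eta=1+O(\ep)$. Since $\Theta'/\sqrt\Theta=2+O(\ep)$, formula (\ref{g2}) gives
\[
\dot P=\tfrac12(\rd_\xi g^\beta)(\dot\gamma_\beta,\dot\gamma_\beta)=-\frac\beta2(\chi_1''+2\chi_1')+O(\ep).
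\]
For small $\ep$, this bounds $P$ independently of the constant in (\ref{boot}). As $P=g^\beta_{\xi\xi}\dot\xi+g^\beta_{\xi\eta}\dot\eta$, the estimate (\ref{boot}) persists through the layer.

So $\gamma_\beta$ enters ${\mathcal R}$ with the momentum $P_\beta=P_*-\beta+O(\ep)$. After that, $\dot\eta>0$, $\dot\eta\to1$, and $\xi$ stays within $O(\ep)$ of $\xi_\infty$. We fix $\eta_1>3$ so large that $\tau(\eta_1)>p$, that $|\xi-\xi_\infty|<r_0/2$ on this final part of every $\gamma_\beta$, and that
\begin{equation}\label{signs}
P_0>\tfrac12,\qquad P_2<-\tfrac12 .
\end{equation}

\subsection{Shooting}

Let $L$ be large and $(a,\beta)\in[\frac32,\frac52]\times[0,2]$. Let $y_a$ be the point where the outer solution reaches $\xi=-1$. For $y\ge y_a$ it solves (\ref{sol}) for $g^\beta$. We continue it to $y<y_a$ as a solution $U$ of that equation. In the variable $\ell=\log(y_a/y)$, the equation is $D_\ell\dot U=y_a^2e^{-2\ell}\,WU$.

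From $4K_0(y_a)\ge k^{-1}\log(2/\delta)-1$ we get $y_a\le C\delta^{1/(4k)}$, and so $Ly_a^2\to0$. By (\ref{force}) and (\ref{speed}),
\begin{equation}\label{conv}
U\to\gamma_\beta(c\ell-1)\qquad\text{as }L\to\infty,
\end{equation}
in $C^1$ on bounded intervals of $\ell\ge0$, uniformly in $(a,\beta)$.

In ${\mathcal R}$ we introduce
\[
v=\frac1\tau,\qquad P=\tau\dot\xi,\qquad q=\dot\eta,\qquad F=\frac L2y^2\tau,\qquad \kappa=\sqrt{1-v/p},
\]
and write $m=m_\delta(\xi)$. Since $\tau_\eta=2\kappa\tau$, the equation becomes the autonomous system
\begin{equation}\label{sys}
\begin{gathered}
\dot\xi=vP,\qquad \dot v=-2\kappa qv,\qquad \dot F=2(\kappa q-1)F,\\
\dot P=-m'F,\qquad \dot q=\kappa(vP^2-2mF).
\end{gathered}
\end{equation}
It is smooth across $v=0$ and $\delta=0$. Set
\[
H_1=(q-1)^2+2mF,\qquad H_2=P-\frac{m'}{2m}\,q .
\]
By (\ref{sys}), the derivatives $\dot\xi,\dot H_1,\dot H_2$ are $O(v)$ as long as $P,q,F$ are bounded. We use $(\xi,v,H_1,H_2)$ as coordinates on the section $\{q=1\}$.\medskip

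\emph{Solutions which come to rest.}
Every point $(\xi,v)=(\xi_0,v_0)$, $P=q=F=0$, is an equilibrium of (\ref{sys}). Its only nonzero eigenvalue is the simple eigenvalue $-2$. By the stable manifold theorem, it has a stable curve which depends smoothly on $(\xi_0,v_0,\delta)$.

For $v_0=0$, the branch $F>0$ of this curve is given by $v=0$, $\xi=\xi_0$, $H_1=1$, $H_2=0$. On it $\dot q=-q(2-q)$, so it crosses $\{q=1\}$ transversally. The crossing persists for small $v_0$. At the crossing point, $\xi=\xi_0+O(v_0)$ and $v=v_0\exp(2\int\kappa q\,d\ell)$, where the integral is taken over the forward orbit. Hence $(\xi_0,v_0)\mapsto(\xi,v)$ is a diffeomorphism near $v_0=0$ which preserves the sign of $v$.

We conclude that, for $|\xi-\xi_\infty|\le\frac34r_0$ and small $v,\delta>0$, there are continuous functions
\[
H_1^*(\xi,v,\delta)=1+O(v),\qquad H_2^*(\xi,v,\delta)=O(v)
\]
with the following property. The forward orbit of the point $(\xi,v,H_1^*,H_2^*)$ of the section stays in ${\mathcal R}$ and converges to an equilibrium with $v_0>0$. Along it, $P,q=O(F)=O(e^{-2\ell})$.\medskip

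\emph{The solution coming from infinity.}
We take $\ell_0$ large, and then $L$ large. Below, $o(1)$ denotes quantities which can be made arbitrarily small in this way, uniformly in $(a,\beta)$. By (\ref{conv}), at $\ell=\ell_0$ we have
\[
v=o(1),\quad F=o(1),\quad q=c+o(1),\quad P=cP_\beta+o(1),\quad |\xi-\xi_\infty|\le\tfrac12r_0+o(1).
\]
Recall that $c\ge3/2$. As long as $q\ge1$ we have $\dot v\le-v$. By a continuity argument, $\xi,H_1,H_2$ then change only by $O(v(\ell_0))$; indeed, bounds on $H_1$ and $H_2$ give bounds on $P,q,F$.

The value $q=1$ is reached in finite time. Otherwise $(\log F)^{\displaystyle\cdot}\ge-Cv$ would keep $F$ above a positive constant, and then $\dot q$ would eventually stay below a negative constant. At the first time when $q=1$, we have $2mF=(c-1)^2+o(1)$, so $\dot q<0$. Therefore the crossing point depends continuously on $(a,\beta)$. At this point
\[
H_1-H_1^*=c(c-2)+o(1),\qquad H_2-H_2^*=c\Big(P_\beta-\frac{m'}{2m}\Big)+o(1).
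\]
By (\ref{speed}), the first difference is negative for $a=3/2$ and positive for $a=5/2$. By (\ref{exit}) and (\ref{signs}), the second one is positive for $\beta=0$ and negative for $\beta=2$. The Poincar\'e--Miranda theorem gives a pair $(a,\beta)$ for which both vanish.\medskip

For this pair, $U(y)$ converges in $S$ as $y\to0$, and $U'=O(y)$. Thus $U(|x|)$ is a $C^1$ weak solution of $\Delta U+\sum_j\Gamma(U)(\rd_jU,\rd_jU)=WU$ on $\R^2$, and it is smooth by elliptic regularity. The behavior at infinity follows from $U_1=\tanh(k\hat\xi_a/2)$. This proves (i). The image of $U$ is relatively compact, so we may take
\[
\phi=\phi_1+\beta\,(\phi_2^{\eta_1}-\phi_2^{\eta_2})
\]
with $\eta_2>\max|\eta\circ U|$. This function has compact support in $\Omega\setminus\{0\}$, and $\|\phi\|<\ep_0/2$.

It remains to check (ii). The geodesic $\gamma_\beta$ meets $\{|\eta|=2\}$ exactly once, and there $\dot\xi>0$ and $\dot\eta>0$. By (\ref{conv}) the same is true of $U$, because $\eta=0$ for $\ell\le0$ and $U\in{\mathcal R}$ for $\ell\ge\ell_0$. Let $y_*$ be this point. By (\ref{force}) and (\ref{exit}), the two components of $WU$ have opposite signs at $y_*$. Hence $WU$ is not parallel to $U'$, and the proof is complete. \hfill$\square$

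\section{Proof of Proposition \ref{P2}}

We apply the pseudo-conformal substitution $V=EZ$ with $E=s\,e^{-iy^2/(4s)}$. It turns (\ref{V}) into
\begin{equation}\label{Z}
Z_{yy}+y^{-1}Z_y-Z+iZ_s=(W-1)Z-E^{-1}\Gamma(EZ)\big((EZ)_y,(EZ)_y\big).
\end{equation}
We solve (\ref{Z}) as an evolution in $y$, at the level of Taylor series in $s$. The two solutions are treated together, with the following notation:
\[
\begin{array}{llll}
\text{inner case:}& 0\le y\le y_+,\ \ y_0=0,& r(y)=y_++1-y,& b_0=U(0);\\[2pt]
\text{outer case:}& y\ge y_-,\ \ y_0=\infty,& r(y)=y,& b_0=(a_0,0,0).
\end{array}
\]
Note that $r(y)+|y-y'|=r(y')$ when $y'$ lies between $y_0$ and $y$.\medskip

\emph{Step 1: a scale of algebras.}
For a formal power series $f=\sum f_n\theta^n/n!$ in a real variable $\theta$, we put
\[
\|f\|_r=\sum_{n\ge0}\frac{r^{2n}}{(2n)!}\,|f_n| .
\]
The binomial theorem gives
\begin{equation}\label{shift}
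\sum_{j\ge0}\frac{d^{2j}}{(2j)!}\,\|\rd_\theta^jf\|_r\le\|f\|_{r+d} .
\end{equation}
We have $\binom{2n}{2n_1,\dots,2n_m}\ge\binom n{n_1,\dots,n_m}^2$, and $\binom n{n_1,\dots,n_m}\ge m!$ if all $n_j\ge1$. Hence $\|\cdot\|_r$ is submultiplicative, and
\[
\|f^1\cdots f^m\|_r\le\frac1{m!}\prod_j\|f^j\|_r\qquad\text{if no $f^j$ has a constant term.}
\]
Since $\Gamma$ is Gevrey, the $m$-th term of the formal composition
\[
\Gamma(f)=\sum_m\frac1{m!}\Gamma^{(m)}(f_0)(f-f_0)^m
\]
has norm at most $C^{m+1}(m!)^{-1/2}\|f\|_r^m$, for $f_0$ in a compact subset of $\Omega$. The same applies to each derivative of $\Gamma$. By Taylor's formula, $f\mapsto\Gamma(f)$ is a smooth map for the norm $\|\cdot\|_r$, with bounds independent of $r$.

Let ${\mathcal X}$ be the Banach space of $\C^3$-valued series $Y(y)$, with coefficients of class $C^1$ in $y$, for which
\[
n_Y(y)=e^{4y/5}\big(\|Y(y)\|_{r(y)}+\|Y_y(y)\|_{r(y)}\big)
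\]
is bounded. In the outer case, we also require that the third component vanish for $y\ge y_1$, where $y_1$ is large. We regard $U$ as an element of ${\mathcal X}$ which is constant in $\theta$.\medskip

\emph{Step 2: the linear equation.}
Let ${\sf k}(y,y',\lambda)$ solve $(\rd_y^2+y^{-1}\rd_y-1-\lambda){\sf k}=0$ with ${\sf k}=0$ and ${\sf k}_y=1$ at $y=y'$. Equivalently,
\[
{\sf k}(y)=y'\log\frac y{y'}+(1+\lambda)\int_{y'}^yy''\log\frac y{y''}\ {\sf k}(y'')\,dy'' .
\]
Put $d=|y-y'|$. We iterate this equation, using $\sqrt{yy'}\,|\log(y/y')|\le d$. The coefficients of $(1+\lambda)^n$ in ${\sf k}$ and ${\sf k}_y$ are then bounded by
\[
\sqrt{\frac{y'}y}\,\frac{d^{2n+1}}{(2n+1)!}\qquad\text{and}\qquad\max\Big(1,\frac{y'}y\Big)\frac{d^{2n}}{(2n)!},
\]
respectively. Write ${\sf k}=\sum{\sf k}_j\lambda^j$. Since $\binom nj\le\binom{2n}{2j}$, we obtain in both cases
\[
|{\sf k}_j|+|\rd_y{\sf k}_j|\le C(1+d)^2e^d\,\frac{d^{2j}}{(2j)!}\qquad\text{for $y'$ between $y_0$ and $y$.}
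\]
The operator
\[
{\mathcal G}f(y)=\int_{y_0}^y\sum_j{\sf k}_j(y,y')(-i\rd_\theta)^jf(y')\,dy'
\]
is a right inverse of ${\mathcal P}=\rd_y^2+y^{-1}\rd_y-1+i\rd_\theta$. By (\ref{shift}), it satisfies
\begin{equation}\label{green}
n_{{\mathcal G}f}(y)\le C\,\Big|\int_{y_0}^ye^{-y'/2}\cdot e^{2y'}\|f(y')\|_{r(y')}\,dy'\Big| .
\end{equation}

Next, let $\sum c_j(y)\lambda^j$ be the expansion of $I_0(y\sqrt{1+\lambda})$ in the inner case, and of $K_0(y\sqrt{1+\lambda})$ in the outer case. Cauchy's estimate on $|\lambda|=1/10$ gives $|c_j|+|c_j'|\le C10^je^{-9y/10}$. Let ${\mathcal B}$ be the space of series ${\bf b}$ with finite norm $\sup_n100^n|{\bf b}_n|$; in the outer case we take the third component to be zero. Then
\[
{\mathcal H}{\bf b}=\sum_jc_j(y)(-i\rd_\theta)^j{\bf b}
\]
satisfies ${\mathcal P}{\mathcal H}{\bf b}=0$. The map ${\mathcal H}:{\mathcal B}\to{\mathcal X}$ is bounded, because $\sum_n100^{-n}r^{2n}/(2n)!\le e^{r/10}$.\medskip

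\emph{Step 3: the fixed point.}
For small real $\alpha$, we set
\[
E_\alpha=(1+\alpha\theta)\exp\Big(\frac{-i\alpha y^2}{4(1+\alpha\theta)}\Big),
\]
\[
{\mathcal N}(\alpha,Y)=(W-1)Y-E_\alpha^{-1}\Gamma(E_\alpha Y)\big((E_\alpha Y)_y,(E_\alpha Y)_y\big).
\]
If $\alpha=1/s$ and $Y$ is the Taylor series of $\theta\mapsto sZ(y,s+\theta)$, then (\ref{Z}) becomes ${\mathcal P}Y={\mathcal N}(\alpha,Y)$. We therefore consider
\begin{equation}\label{fix}
Y={\mathcal H}{\bf b}+{\mathcal G}{\mathcal N}(\alpha,Y).
\end{equation}
By Proposition \ref{P1} (i), it holds for $(\alpha,{\bf b},Y)=(0,b_0,U)$.

We claim that ${\mathcal N}$ is smooth near $(0,U)\in\R\times{\mathcal X}$, as a map into the space with norm $\sup_ye^{2y}\|\cdot\|_{r(y)}$. On bounded ranges of $y$ this follows from Step 1, since $E_\alpha^{\pm1}$ is analytic in $\alpha$ for each $\|\cdot\|_r$. For $y\ge y_1$, we are near $0$ in the totally geodesic divisor $\{w=0\}$, where $\Gamma(z)(X,X)=2(\bar z\cdot X)X/(1-|z|^2)$. There
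\[
{\mathcal N}=-\frac{2(\bar Y\cdot X)X}{1-(1+\alpha\theta)^2\,\bar Y\cdot Y},\qquad X=(1+\alpha\theta)Y_y-\frac{i\alpha y}2Y .
\]
For large $y_1$ the denominator is inverted by a Neumann series. This expression and its derivatives in $(\alpha,Y)$ are bounded by $e^{-12y/5}$ times powers of $y$, which proves the claim.

Let ${\mathcal T}={\mathcal G}\,\rd_Y{\mathcal N}(0,U)$. Since ${\mathcal N}$ acts pointwise in $y$, (\ref{green}) gives
\[
n_{{\mathcal T}Y}(y)\le C_1\Big|\int_{y_0}^ye^{-y'/2}n_Y(y')\,dy'\Big| .
\]
Thus $\|{\mathcal T}\|\le1/2$ for the equivalent norm $\sup_yn_Y(y)\exp(-2C_1|\int_{y_0}^ye^{-y'/2}dy'|)$. For $(\alpha,{\bf b})$ near $(0,b_0)$, the right side of (\ref{fix}) is then a uniform contraction of a small ball around $U$. Its fixed point ${\mathcal Y}(\alpha,{\bf b})$ is smooth in $(\alpha,{\bf b})$. By symmetry, ${\mathcal Y}(0,R_\sigma b_0)=R_\sigma U$ for small $\sigma$.\medskip

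\emph{Step 4: the choice of data.}
Let $B^0(s)$ be a smooth matrix function, equal to $s^{-1}R_{\sigma(s)}$ times a cut-off which is $0$ for $s\le2$ and $1$ for $s\ge3$. Take a Schwartz function $\varpi$ with $\int\varpi=1$ whose Fourier transform is supported in $(-\frac1{200},\frac1{200})$. Then $\int(1+|\theta|)^j|\varpi^{(n)}|\,d\theta\le C_j100^{-n}$ for all $j,n$. Hence $B=\varpi*B^0$ satisfies
\[
|\rd_s^j(B-B^0)|\le C_js^{-2-j},\qquad |\rd_s^jB^{(n)}|\le C_j100^{-n}s^{-2-j}\quad(n\ge1)
\]
for large $s$. Let ${\bf B}(s)$ be the Taylor series of $\theta\mapsto sB(s+\theta)$. These bounds say that ${\bf B}(s)b_0-R_{\sigma(s)}b_0=\cO(s^{-1})$ in ${\mathcal B}$. Since $\sigma(s)\to0$ and ${\mathcal Y}$ is smooth, the chain rule gives
\begin{equation}\label{symb}
Y(s):={\mathcal Y}\big(1/s,\,{\bf B}(s)b_0\big)=R_{\sigma(s)}U+\cO(s^{-1})\qquad\text{in }{\mathcal X}.
\end{equation}

We check that this family of formal solutions comes from a true solution. Call a family $Y(s)\in{\mathcal X}$ \emph{coherent} if the functions $Z_n=s^{-1}Y_n(s)$ satisfy
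\[
Z_n(y,s')-Z_n(y,s)=\int_s^{s'}Z_{n+1}(y,s'')\,ds''\qquad(n\ge0),
\]
together with the same identities for $\rd_yZ_n$. The family ${\bf B}(s)U$ is coherent, and it tends to $U$ in ${\mathcal X}$. Coherence is preserved by the right side of (\ref{fix}) with $(\alpha,{\bf b})=(1/s,{\bf B}(s)b_0)$, by the chain rule and dominated convergence. It is also preserved by uniform limits. The Picard iteration starting from ${\bf B}(s)U$ thus shows that the fixed point $Y(s)$ is coherent.

Consequently $Z=Z_0$ is smooth in $s$ and solves (\ref{Z}), and $V=e^{-iy^2/(4s)}Y_0(s)$ solves (\ref{V}). By (\ref{symb}), the required bounds for $V-R_{\sigma(s)}U$ hold for any number of derivatives in $s$ and at most one derivative in $y$. The bounds for higher derivatives in $y$ follow inductively from (\ref{V}) and (\ref{sol}). Near $y=0$ we use for this the interior elliptic estimates in $\R^2$. They apply because $V(|x|,s)$ and its derivatives in $s$ are Lipschitz in $x$, so that the equation holds weakly across $x=0$. They also give the smoothness at $x=0$. \hfill$\square$

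\section{Appendix: Two geometric lemmas}

\noindent{\it Proof of Lemma \ref{L1}.}
We compute the curvature of $g_0$ at a point $(0,w)$ with $w>0$. The tangent space is the orthogonal sum of the horizontal space $\C^2$ and the vertical line $\C$.

The real points of $\Omega$ form a totally geodesic submanifold with metric $d\eta^2+\tau g[h]$, and $g[h]$ has curvature $-1/p$ on the real disc. We also have $(\rd_\eta\sqrt\tau)^2=\psi^2-1/p$. The fiber $\{z=0\}$ is totally geodesic, with metric $d\eta^2+\Theta\,(d\arg w)^2$. By the formulas for warped products, a totally real horizontal plane, a plane spanned by a horizontal and a vertical vector, and the vertical plane have the curvatures $-a_1$, $-a_2$ and $-a_3$, where
\[
a_1=\frac{\psi^2}\tau,\qquad a_2=2\psi\psi',\qquad a_3=2\Theta''.
\]
Clearly $a_1,a_2>0$, and a short computation gives
\begin{equation}\label{det}
a_1a_3-a_2^2=\frac{4\psi^3}{\tau^2}\,(\tau^2\psi')'=\frac{4\psi^3b'}{\tau^2}>0 .
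\end{equation}

A K\"ahler curvature tensor is a Hermitian form on ${\rm Sym}^2(\C^2\oplus\C)$. Under the isotropy group $U(2)$, this space is the sum of three inequivalent irreducible representations. Hence our tensor is a linear combination of the tensors of constant holomorphic curvature of $\C^2\oplus\C$, of $\C^2$ and of $\C$. It is therefore determined by $a_1,a_2,a_3$.

Given a real plane, choose an orthonormal basis $X,Y$ whose horizontal parts are orthogonal, with squared lengths $\lambda_1,\lambda_2$. Split $\omega(X,Y)=\omega_H+\omega_V$ into the horizontal and vertical contributions. The sectional curvature $K$ of the plane is given by
\[
-K=a_1(\lambda_1\lambda_2+3\omega_H^2)+a_2\big(\lambda_1(1-\lambda_2)+\lambda_2(1-\lambda_1)+6\omega_H\omega_V\big)+a_3\omega_V^2 .
\]
We have $\omega_H^2\le\lambda_1\lambda_2$ and $\omega_V^2=(1-\lambda_1)(1-\lambda_2)$. Thus $\lambda_1(1-\lambda_2)+\lambda_2(1-\lambda_1)\ge2|\omega_H\omega_V|$, and
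\[
-K\ge4a_1\omega_H^2-4a_2|\omega_H\omega_V|+a_3\omega_V^2 .
\]
By (\ref{det}), this is positive unless $\omega_H=\omega_V=0$. In that case one of the $\lambda_j$ equals $1$, and $-K\ge\min(a_1,a_2)>0$.

The $a_j$ are continuous on $[1,\infty)$, satisfy the same strict inequalities at $\tau=1$, and are constant for $\tau\ge p$. So the curvature of $g_0$ lies between two negative constants on all of $\Omega$. This property is stable under $C^2$-small changes of the metric, and the lemma follows. \hfill$\square$\bigskip

\noindent{\it Proof of Lemma \ref{L2}.}
Let $\zeta=e^{2\pi i/p}$, ${\sf E}={\mathbb Q}(\zeta)$ and ${\sf F}={\sf E}\cap\R$. Choose an algebraic integer $d_0\in{\sf F}$ which is positive and whose other conjugates are all negative. Let ${\sf G}$ be the group of matrices in $GL_4({\mathbb Z}[\zeta])$ which preserve
\[
H=-d_0|z_0|^2+|z_1|^2+|z_2|^2+|z_3|^2 .
\]
This form is positive definite at all the other real places of ${\sf F}$. Hence ${\sf G}$ is a cocompact lattice in $U(3,1)$ by \cite{BH}, and it acts on $\B^3$. It contains $\iota={\rm diag}(1,1,1,\zeta)$. Let ${\sf G}_n$ be the normal subgroup of elements congruent to the identity modulo $n!$, and let ${\sf G}_n'=\langle\iota\rangle{\sf G}_n$.

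Fix a large $R$. By cocompactness, the elements which move some point of $\B^3$ by at most $R$ form finitely many conjugacy classes. So, for large $n$, every nontrivial element of ${\sf G}_n$ moves every point by more than $R$. A nontrivial point stabilizer in ${\sf G}_n'$ then injects into ${\sf G}_n'/{\sf G}_n\cong{\mathbb Z}/p$. It is thus generated by an element $\jmath\equiv\iota$ mod $n!$ of order $p$.

We claim that, for large $n$, every such $\jmath$ is conjugate to $\iota$ in $U(3,1)$. There are finitely many conjugacy classes of torsion elements in ${\sf G}$. So it suffices to treat a torsion element $\jmath$ which, for every $n$, has a conjugate congruent to $\iota$ modulo $n!$. Such a $\jmath$ has the characteristic polynomial of $\iota$. Hence it has an eigenvector $e\in{\sf E}^4$ with eigenvalue $\zeta$, and it is the identity on $e^\perp$. We must show that $H(e)>0$.

At a finite place of ${\sf F}$, the conjugating matrices are integral, so they have a limit point. This limit preserves $H$ and maps $e$ to a vector $(0,0,0,\lambda)$. Thus $H(e)=\lambda\bar\lambda$ is a local norm from ${\sf E}$. At the other real places $H(e)$ is positive, so it is a local norm there as well. By Hilbert's reciprocity law, the number of places where an element of ${\sf F}^\times$ fails to be a local norm is even. Therefore $H(e)>0$ at the remaining place, which proves the claim.

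So the points with nontrivial stabilizer form a union of complex hyperplanes. Two distinct ones, fixed by $\jmath_1$ and $\jmath_2$, are at distance at least $R/2$. Otherwise $\jmath_2\jmath_1^{-1}\in{\sf G}_n$ would move some point by less than $R$. The tubes of radius $R/4$ around these hyperplanes are thus disjoint, and ${\sf G}_n'$ permutes them. The quotient of each tube by its reflection is a set $\{\tau<\tau_R\}\subset\Omega$, where $\tau_R\to\infty$ as $R\to\infty$. This identification is unique up to holomorphic isometries of $g_0$.

It follows that $\B^3/{\sf G}_n'$ is a compact complex manifold. We give it the metric $g_0$ on the images of the tubes, and the complex hyperbolic metric elsewhere. If $\tau_R>p$, this is a smooth K\"ahler metric, and it has negative sectional curvature by Lemma \ref{L1}. Finally, an element of ${\sf G}_n'$ which moves the origin by at most $R$ belongs to $\langle\iota\rangle$. So the image in $\Omega$ of the ball of radius $R/4$ about the origin embeds into $\B^3/{\sf G}_n'$. These images exhaust $\Omega$ as $R\to\infty$. \hfill$\square$

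\end{document}
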